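# Sharp estimates for oscillatory integral operators via factorisation of weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** A short proof is given of the theorem of Guth, Hickman and Iliopoulou on $L^p$ bounds for Hörmander-type operators with positive-definite phase. It covers every dimension and the endpoint exponents, and uses no wave packets, polynomial partitioning, Kakeya estimates or refined decoupling. The main step is the sharp $k$-linear estimate, which is derived from the chain rule for conditional probabilities, the recursion behind the fast Fourier transform and a $TT^*$ argument.

## 1. Introduction

### 1.1. Statement of results

Let $n\ge2$, write $e(t):=e^{2\pi it}$ and let $B^d\subset\mathbb R^d$ be the unit ball. Fix a smooth phase $\phi\colon B^n\times B^{n-1}\to\mathbb R$ and a smooth amplitude $a$ compactly supported in that set. Two hypotheses are imposed.

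- **H1)** The $(n-1)\times n$ matrix $\partial^2_{\omega x}\phi$ has rank $n-1$ everywhere. Its kernel is then spanned by the normalised wedge product $G(x;\omega)$ of its rows.
- **H2⁺)** The matrix $\partial^2_{\omega\omega}\langle\partial_x\phi(x;\omega),G(x;\omega_0)\rangle|_{\omega=\omega_0}$ is positive-definite at each $(x;\omega_0)\in\operatorname{supp}a$.

For $\lambda\ge1$ put $\phi^\lambda(x;\omega):=\lambda\phi(x/\lambda;\omega)$, $a^\lambda(x;\omega):=a(x/\lambda;\omega)$ and
$$T^\lambda f(x):=\int e(\phi^\lambda(x;\omega))\,a^\lambda(x;\omega)f(\omega)\,d\omega .$$

**Theorem 1.1** (Guth–Hickman–Iliopoulou [GHI]). *Under H1) and H2⁺), for every $\varepsilon>0$ and $\lambda\ge1$,*
$$\|T^\lambda f\|_{L^p(\mathbb R^n)}\lesssim_{\varepsilon,\phi,a}\lambda^\varepsilon\|f\|_{L^p(B^{n-1})},$$
*provided that $p\ge2\cdot\frac{3n+1}{3n-3}$ for $n$ odd and $p\ge2\cdot\frac{3n+2}{3n-2}$ for $n$ even.*

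The purpose of this article is to give a simpler proof. Three results are quoted: stationary phase, Hörmander's $L^2$ bound and Bourgain's subcritical decoupling inequality for the paraboloid. They are stated in §3.1, and all three are also inputs to [GHI].

### 1.2. Historical remarks

Hörmander [H] posed the problem and settled the case $n=2$. Stein [St], Lee [L] and Bourgain–Guth [BG] obtained successively larger ranges in higher dimensions. The range in Theorem 1.1 is optimal for the class as a whole [GHI, §2].

The proof in [GHI] extends the polynomial partitioning method of [G2]. It involves an induction on both radius and dimension, the geometry of curved tubes near varieties, transverse equidistribution, and a comparison of wave packets across scales.

Gao–Wu–Xi [GWX] found a second proof for odd $n$, and Ballesta-Yagüe–Hickman–Roy [BHR] treated arbitrary signature for odd $n$. Following Wang–Wu [WW], these works combine variable coefficient refined decoupling, which rests on the full Bourgain–Demeter theorem, with incidence bounds for tubes. For the sharp even-dimensional exponent, [GWX] appeals to [GHI]. The argument below treats both parities at once.

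### 1.3. Multilinear estimates

Operators $T_1^\lambda,\dots,T_k^\lambda$ as above are called *transverse* if $|\bigwedge_jG_j(x;\omega_j)|$ has a positive lower bound over all choices of $(x;\omega_j)\in\operatorname{supp}a_j$. Theorem 1.1 will be deduced from the following statement, which appears in [GHI] as the $k$-linear Hörmander conjecture.

**Theorem 1.2.** *Let $2\le k\le n$ and let $T_1^\lambda,\dots,T_k^\lambda$ be transverse operators satisfying H1) and H2⁺). If $p\ge\bar p(k,n):=\frac{2(n+k)}{n+k-2}$ and $\varepsilon>0$, then*
$$\Big\|\prod_{j=1}^k|T_j^\lambda f_j|^{1/k}\Big\|_{L^p(\mathbb R^n)}\lesssim\lambda^\varepsilon\prod_{j=1}^k\|f_j\|_2^{1/k},$$
*with a constant independent of $\lambda\ge1$ and the $f_j$.*

The case $k=2$ is due to Lee [L], building on Tao [Ta], and $k=n$ to Bennett–Carbery–Tao [BCT]. For extension operators, $k=n-1$ was treated by Bejenaru [Be2] and $k=n-2$ by Temur [Te]. The recent preprint [X] treats extension operators for all $2\le k<n$, without the $\lambda^\varepsilon$ loss, using wave packets and polynomial partitioning. None of these results is used here.

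### Structure of the article

- In §2 the ideas of the proof and their origins are described.
- In §3 the two main tools are established.
- In §§4–6 Theorem 1.2 is reduced to two weighted $L^2$ estimates and proved.
- In §7 Theorem 1.1 is deduced by the Bourgain–Guth method.

## 2. Key features of the analysis

This section is purely motivational. Suppose that $T_j^\lambda$ propagates roughly in the direction $e_j$.

**1) Factorisation.** An $L^p$ bound is dual to a weighted $L^2$ bound involving an arbitrary probability distribution $\mu$. Expanding the co-ordinates in a large base and applying the chain rule to the digits gives $\mu=W_1\cdots W_k$. For $j\ge2$, the factor $W_j$ is an average of rough hypersurfaces transverse to $e_j$. The factor $W_1$ is an average of rough $(k-1)$-dimensional sheets nearly parallel to $e_2,\dots,e_k$.

The construction is a multiscale relative of Knothe's rearrangement [K], and was suggested by the Lipschitz coverings of Alberti–Csörnyei–Preiss [ACP]. The scheme of deducing a multilinear inequality from a factorisation and linear weighted bounds appears in Carbery–Hänninen–Valdimarsson [CHV].

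**2) Rough sheets behave like planes.** The usual $L^2$ bound for a non-degenerate phase survives on these sheets, at the cost of a constant per digit. This follows from the Cooley–Tukey recursion, which Dyatlov–Jin [DJ1] used in a similar way for the fractal uncertainty principle; see [DJ2] for non-linear phases. Constants are absorbed by taking the base large, as in [G1, Be1].

**3) Curvature.** Between two sheets at distance $D$, the operator $T_1^\lambda(T_1^\lambda)^*$ has norm about $D^{-(n-k)/2}$. Indeed, by H2⁺) the mixed Hessian of its phase is semi-definite with kernel spanned by $e_1$, and so is non-degenerate along the sheets. The argument of Tomas [To] then gives an $L^2$ bound with weight $W_1^\kappa$, where
$$\kappa:=\frac2{n-k+2}.$$
The exponent $\bar p(k,n)$ comes from the identity $\kappa^{-1}+(k-1)=(n+k)/2$.

## 3. Basic analytic preliminaries

### 3.1. Standard results

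**(A) Stationary phase** [So, §1.1]. Let $\chi$ be smooth and supported in a ball $U\subset\mathbb R^d$, let $\Phi(z;\omega)$ be smooth and real for $\omega\in2U$, and put $\mathcal I(z):=\int e(D\Phi(z;\omega))\chi(\omega)\,d\omega$ for $D\ge1$.

If $|\partial_\omega\Phi|\ge c>0$ on $\operatorname{supp}\chi$, then $|\mathcal I|\lesssim_ND^{-N}$. If $\pm\partial^2_{\omega\omega}\Phi\ge c$ on $2U$ and $\Phi(z;\cdot)$ has a critical point $\omega_*(z)\in U$, then
$$\mathcal I(z)=D^{-d/2}e\big(D\Phi(z;\omega_*(z))\big)\,b(z),\qquad|\partial^\alpha b|\lesssim_\alpha1 .$$
The constants depend on $c$, $U$, $\chi$ and bounds for the derivatives of $\Phi$, but not on $D$.

**(B) The $L^2$ bound** [H]. Under H1), $\|T^\lambda f\|_2\lesssim\lambda^{1/2}\|f\|_2$.

**(C) Subcritical decoupling** ([Bo]; see also [BD, Theorem 1.1]). Let $l\ge1$, $2\le p\le2+2/l$ and $A,K\ge1$. Take points $\xi_\theta\in B(0,A)\subset\mathbb R^l$, at most $A$ of which lie in any ball of radius $1/K$. If $F_\theta$ are Schwartz functions on $\mathbb R^{l+1}$ with Fourier support in $\{(\xi,t):|\xi-\xi_\theta|\le A/K,\ |t-|\xi|^2|\le A/K^2\}$, then
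$$\Big\|\sum_\theta F_\theta\Big\|_p\lesssim_{A,\varepsilon}K^\varepsilon\Big(\sum_\theta\|F_\theta\|_p^2\Big)^{1/2}.$$

### 3.2. Removing smooth factors

For a bounded kernel $\mathcal K(x,y)$ on a product of finite measure spaces, $\|\mathcal K\|$ denotes the norm of the associated operator between the $L^2$ spaces. When the measures are the laws of random points $X$ and $Y$, it is written $\|\mathcal K\|_{X,Y}$.

**Lemma 3.1.** *Let $x\mapsto z(x)\in[0,1]^N$ be measurable. If $b(z,y)$ is smooth in $z$ and $|\partial_z^\alpha b|\le A$ for all $\alpha\in\{0,1\}^N$, then*
$$\|b(z(x),y)\,\mathcal K(x,y)\|\le2^NA\|\mathcal K\|.$$

*Proof.* The fundamental theorem of calculus in each variable gives
$$b(z,y)=\sum_{S\subseteq\{1,\dots,N\}}\int_{[0,1]^S}\mathbf 1_{\{t_i\le z_i\text{ for }i\in S\}}\,\partial_Sb\big((t,0),y\big)\,dt,$$
where $\partial_S:=\prod_{i\in S}\partial_{z_i}$. Each integrand is a function of $z$ bounded by $1$ times a function of $y$ bounded by $A$. ∎

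### 3.3. Factorisation

Let $L\ge2$ be a power of $2$ and write $[N]:=\{0,\dots,N-1\}$. A point $x\in[0,1)^n$ has an expansion $x=\sum_{i\ge1}L^{-i}x^i$ with *digits* $x^i\in[L]^n$. For $I\subseteq\{1,\dots,n\}$, the subscript $I$ selects the co-ordinates in $I$.

**Definition 3.2.** A random point $X\in[0,1)^n$ is *$I$-flat to depth $m$* if, for $1\le i\le m$, the block $X_I^i$ is uniform on $[L]^I$ and independent of $(X^1,\dots,X^{i-1})$. It is *strongly* $I$-flat if each such block is moreover independent of $(X^1,\dots,X^{i-1},X^i_{I^c})$.

Let $R=L^m$ and identify $x\in[R]^n$ with $x/R$. A function $W$ on $[R]^n$ is a *(strong) $I$-weight* if $R^{-|I|}W$ is the law of a point which is (strongly) $I$-flat to depth $m$.

**Lemma 3.3.** *Let $J_1,\dots,J_k$ partition $\{1,\dots,n\}$. Every probability distribution $\mu$ on $[R]^n$ factorises as $\mu=W_1\cdots W_k$, where $W_j$ is a $J_j^c$-weight and $W_1$ is strong.*

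*Proof.* List the blocks of digits in the order
$$x^1_{J_1},\dots,x^1_{J_k},\ x^2_{J_1},\dots,x^2_{J_k},\ \dots,\ x^m_{J_k}.$$
Let $v_{i,j}(x)$ be the conditional probability under $\mu$ of the block $x^i_{J_j}$ given all its predecessors. The uniform law is used if the conditioning event is null. Set $W_j:=\prod_iv_{i,j}$, so that $\mu=\prod_jW_j$ by the chain rule.

Now generate a random point block by block, in the same order. Use $v_{i,j}$ for the blocks indexed by $J_j$, and a fresh uniform choice for every other block. This point has law $R^{-|J_j^c|}W_j$ and is $J_j^c$-flat. For $j=1$ it is strongly flat, because $J_1$ comes first within each digit. ∎

**Lemma 3.4.** *Let $W$ be a strong $I$-weight and $P\subseteq[0,R)^n$ a dyadic cube of side $r\ge1$.*

1. *$W(P):=\sum_{x\in P}W(x)\le r^{|I|}$. In particular, $W\le1$.*
2. *Suppose $W(P)>0$, and let $X_P$ have law $W\mathbf 1_P/W(P)$, rescaled from $P$ to $[0,1)^n$. If $L^{m'}\le r$, then $X_P$ is $I$-flat to depth $m'$. It is strongly so if $r$ is a power of $L$.*

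*Proof.* Let $X$ have law $R^{-|I|}W$. Then $X_I$ is uniform on $[R]^I$, which gives 1. If $r$ is a power of $L$, conditioning on $P$ merely fixes some initial digits, and 2 is immediate.

In general, let $P_1\subseteq P$ be a dyadic cube of side at least $L$. For some $i$, the event $X\in P_1$ involves only $X^1,\dots,X^{i-1}$, $X^i_{I^c}$ and some leading binary bits of $X^i_I$. All subsequent bits of $X_I$ are uniform and independent of these data. Hence, given $X\in P_1$, the next $\log_2L$ bits of $X_I$ are uniform. Apply this to the cubes $P_1$ of side $r,r/L,\dots,r/L^{m'-1}$. ∎

### 3.4. Oscillatory integrals against flat measures

Let $1\le l\le n'\le n$. Write $x=(x',x'')\in\mathbb R^n$ and $y=(y',y'')\in\mathbb R^{n'}$ with $x',y'\in\mathbb R^l$; the variable $y''$ may be absent. Consider a block-diagonal map
$$Mx=(Ax',A_0x''),\qquad\|A\|,\ \|A^{-1}\|,\ \|A_0\|\le C_0 .$$

**Proposition 3.5.** *Let $\psi$ be smooth and real on $[0,1]^n\times[0,1]^{n'}$, with*
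$$\|\partial_x^\alpha(\partial^2_{yx}\psi-M)\|\le1/L\qquad\text{for }|\alpha|\le n.\tag{3.1}$$
*If $X$ is flat and $Y$ is strongly flat in the primed co-ordinates, both to depth $m$, then*
$$\|e(L^m\psi)\|_{X,Y}\le C_1^mL^{-ml/2},$$
*where $C_1\ge1$ depends only on $n$ and $C_0$.*

*Proof.* Throughout, $C$ depends only on $n$ and $C_0$.

*A single digit.* Let $\mathbf a\in[L]^n$ and $\mathbf b\in[L]^{n'}$ be random, with $\mathbf a'$ uniform and $\mathbf b'$ uniform and independent of $\mathbf b''$. Then
$$\|e(\langle M\mathbf a,\mathbf b\rangle/L)\|_{\mathbf a,\mathbf b}\le CL^{-l/2}.\tag{3.2}$$
Indeed, by Jensen's inequality one may condition on $\mathbf b''$. The factor $e(\langle A_0\mathbf a'',\mathbf b''\rangle/L)$ is then a unimodular function of $\mathbf a$ and can be dropped. Write $A\mathbf a'=q+z$ with $q\in\mathbb Z^l$ and $z\in[0,1)^l$. Lemma 3.1 removes the factor $e(\langle z,\mathbf b'\rangle/L)$. As $\mathbf a'$ ranges over $[L]^l$, the vector $q$ visits each residue class modulo $L$ at most $C$ times. Thus (3.2) follows from Parseval's identity on $(\mathbb Z/L\mathbb Z)^l$.

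*Splitting the phase.* The proposition is trivial for $m=0$. Let $m\ge1$ and assume it for $m-1$. Subtracting $\psi(0,y)$ from $\psi$ does not change the norm, so by (3.1) one may suppose that
$$\partial_y\psi(x,y)=Mx+\mathcal E(x,y),\qquad|\partial_x^\alpha\mathcal E|\le C/L\quad\text{for }|\alpha|\le n.$$
Isolate the *first* digit $\mathbf a$ of $x$ and the *$m$th* digit $\mathbf b$ of $y$:
$$x=\frac{\mathbf a+\tilde x}L,\qquad y=\tilde y+\frac{\mathbf b+s}{L^m},\qquad\tilde y:=\sum_{i<m}L^{-i}y^i,$$
where $\tilde x$ and $s$ lie in unit cubes. Let $\bar{\mathcal E}(x,y)$ be the mean of $\mathcal E(x,\cdot)$ on the segment from $\tilde y$ to $y$. Then
$$L^m\psi(x,y)=L^m\psi(x,\tilde y)+\frac{\langle M\mathbf a,\mathbf b\rangle}L+\Big\langle M\tilde x,\frac{\mathbf b}L\Big\rangle+\Big[\langle Mx,s\rangle+\langle\bar{\mathcal E},\mathbf b+s\rangle\Big].$$
Since $|\mathbf b|\le CL$, the derivatives of order at most $n$ of the third term in $\tilde x$, and of the bracket in $x$, are bounded by $C$. Two applications of Lemma 3.1 remove these terms at a cost of $C$. The remaining kernel is
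$$e\big(L^{m-1}\psi_{\mathbf a}(\tilde x,\tilde y)\big)\,e\big(\langle M\mathbf a,\mathbf b\rangle/L\big),\qquad\psi_{\mathbf a}(\tilde x,y):=L\psi\Big(\frac{\mathbf a+\tilde x}L,y\Big),$$
and each $\psi_{\mathbf a}$ again satisfies (3.1).

*Closing the induction.* This kernel maps a function $g$ to $\mathbf E\big[e(L^{m-1}\psi_{\mathbf a}(\tilde x,\tilde Y))\,g_{\mathbf a}(\tilde Y)\big]$, where
$$g_{\mathbf a}(\tilde Y):=\mathbf E\big[e(\langle M\mathbf a,Y^m\rangle/L)\,g(Y)\,\big|\,\tilde Y\big].$$
Given $X^1=\mathbf a$, the point $\tilde X$ is flat to depth $m-1$, whilst $\tilde Y$ is strongly flat to depth $m-1$. By induction, the squared norm of the image is at most
$$\big(C_1L^{-l/2}\big)^{2(m-1)}\sum_{\mathbf a}\mathbf P(X^1=\mathbf a)\,\mathbf E|g_{\mathbf a}(\tilde Y)|^2 .$$
Apply (3.2), conditionally on $\tilde Y$, to the function $\mathbf b\mapsto\mathbf E[g(Y)\mid\tilde Y,\,Y^m=\mathbf b]$. This bounds the sum by $CL^{-l}\,\mathbf E|g(Y)|^2$, and the induction closes if $C_1$ is large enough. ∎

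## 4. Reductions

### 4.1. A more general result

A uniform version of Theorem 1.2 is needed in §7. Fix $c>0$ and a sequence $(A_N)_{N\ge0}$. Consider amplitudes $a_j\in C_c^\infty(\mathbb R^n\times\mathbb R^{n-1})$ and phases $\phi_j$ defined on the $c$-neighbourhoods of their supports, for $1\le j\le k$. These data are *admissible* if the following hold.

1. Each $\operatorname{supp}a_j$ has diameter at most $1/c$, and the derivatives of order $N$ of $a_j$ and $\partial_x\phi_j$ are bounded by $A_N$.
2. On $\operatorname{supp}a_j$, the $n-1$ singular values of $\partial^2_{\omega x}\phi_j$ are at least $c$. So are the eigenvalues of the matrix in H2⁺), for a suitable sign of $G_j$.
3. $|\bigwedge_jG_j(x_j;\omega_j)|\ge c$ whenever $(x_j;\omega_j)\in\operatorname{supp}a_j$ and the $x_j$ are within $c$ of one another.

For a fixed $\rho\ge1$, put $F^\sharp(x):=\sup_{z\in[-\rho,\rho]^n}|F(x+z)|$.

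**Proposition 4.1.** *Let $2\le k\le n$ and $p=\bar p(k,n)$. For admissible data,*
$$\Big\|\prod_{j=1}^k\big((T_j^\lambda f_j)^\sharp\big)^{1/k}\Big\|_p\lesssim\lambda^\varepsilon\prod_{j=1}^k\|f_j\|_2^{1/k},$$
*where the constant depends only on $n$, $c$, $(A_N)$, $\rho$ and $\varepsilon$.*

By compactness, any fixed tuple in Theorem 1.2 is admissible for some parameters. That theorem therefore follows, using the trivial $L^\infty$ bound for larger $p$.

Normalise $\|f_j\|_2\le1$ and set
$$\beta:=\frac2{n+k},\qquad\beta_1:=\frac\beta\kappa=\frac{n-k+2}{n+k},\qquad\beta_2=\dots=\beta_k:=\beta .$$
Then $\sum_j\beta_j=1$ and $p(1-\beta)=2$. It suffices to prove the asymmetric bound
$$\Big\|\prod_{j=1}^k\big((T_j^\lambda f_j)^\sharp\big)^{\beta_j}\Big\|_p\lesssim\lambda^\varepsilon.\tag{4.1}$$
Indeed, the function in Proposition 4.1 is the geometric mean of the $k$ cyclic permutations of the one in (4.1), so Hölder's inequality applies.

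**Convention.** In §§4–6, the constants in $C$ and $O(\cdot)$ depend only on $n$, $c$ and $(A_N)$. The base $L$ is chosen large compared with all of them, and so that $C_1^2\le L^\varepsilon$ in both applications of Proposition 3.5. The constants in $\lesssim$ may also depend on $L$, $\rho$ and $\varepsilon$. One may assume that $\lambda$ is large in terms of all these quantities.

### 4.2. Localisation and choice of co-ordinates

Put $\eta:=L^{-2}$ and choose $R=L^m$ with $\eta\lambda/L<R\le\eta\lambda$. After splitting into $\lesssim1$ pieces, each $f_j$ is supported in a cube $\tau_j$ of side $\eta$, and the norm in (4.1) is taken over a ball of radius $\eta\lambda$.

Unless the product vanishes there, one can choose *base points* $(x_j;\omega_j)\in\operatorname{supp}a_j$ with $\omega_j\in\tau_j$ and $\lambda x_j$ within $\eta\lambda$ of the ball. Let $\mathbf B_j$ and $G_j$ be the values of $\partial^2_{\omega x}\phi_j$ and $G_j(\cdot\,;\cdot)$ at the $j$th base point. Let $H$ be the matrix in H2⁺) for $\phi_1$ at the first.

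The map $H^{-1/2}\mathbf B_1\colon G_1^\perp\to\mathbb R^{n-1}$ is an isomorphism. Choose $G_{k+1},\dots,G_n\in G_1^\perp$ whose images are orthonormal and orthogonal to $H^{-1/2}\mathbf B_1G_j$ for $2\le j\le k$. By admissibility, the matrix $(G_1,\dots,G_n)$ and its inverse have norm $O(1)$. Make the linear change of variables which turns these vectors into $e_1,\dots,e_n$, and set $I:=\{2,\dots,k\}$. In the new co-ordinates:

- **(a)** $\mathbf B_je_j=0$, and deleting the $j$th column of $\mathbf B_j$ leaves a matrix whose inverse has norm $O(1)$.
- **(b)** $\partial^2_{\omega\omega}\partial_{x_1}\phi_1=H$ at the first base point.
- **(c)** $M_0:=\mathbf B_1^\top H^{-1}\mathbf B_1$ is block-diagonal with respect to $I$ and $I^c$, and its $I$-block has an inverse of norm $O(1)$.

For (c), note that $M_0$ is the Gram matrix of the vectors $H^{-1/2}\mathbf B_1e_i$.

After a further splitting and a translation, the domain of integration is $[0,R)^n$. For $x$ in this cube and $\omega\in3\tau_j$, the point $(x/\lambda;\omega)$ is within $O(\eta)$ of the $j$th base point. For $x\in[R]^n$ define
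$$u_j(x):=\sup_{z\in[-C\rho,C\rho]^n}|T_j^\lambda f_j(x+z)|.$$
The estimate (4.1) is now reduced to
$$\Big\|\prod_{j=1}^ku_j^{\beta_j}\Big\|_{\ell^p([R]^n)}\lesssim R^\varepsilon.\tag{4.2}$$

Finally, let $0\le\chi_j\le1$ be a bump function adapted to $3\tau_j$ and equal to $1$ on $\tau_j$. Define $S_j\colon L^2\to\ell^2([R]^n)$ by
$$S_jf(x):=\int e(\phi_j^\lambda(x;\omega))\chi_j(\omega)f(\omega)\,d\omega .$$
For every $W\ge0$ one has
$$\sum_xW(x)u_j(x)^2\lesssim\|W^{1/2}S_j\|^2.\tag{4.3}$$
To see this, choose $z=z(x)$ attaining the supremum in $u_j(x)$. On $\tau_j$, the kernel of $f\mapsto T_j^\lambda f(x+z)$ is that of $S_j$ multiplied by
$$e\big(\phi_j^\lambda(x+z;\omega)-\phi_j^\lambda(x;\omega)\big)\,a_j^\lambda(x+z;\omega).$$
This factor has derivatives $\lesssim1$ in $(x/R,z)$, so Lemma 3.1 applies.

## 5. Weighted $L^2$ estimates

### 5.1. An energy estimate

**Lemma 5.1.** *If $1\le j\le k$ and $W$ is a $\{j\}^c$-weight, then $\|W^{1/2}S_j\|^2\lesssim R^\varepsilon$.*

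*Proof.* One may assume that $f$ is supported in a cube $\bar\omega+\eta[0,1)^{n-1}\subset3\tau_j$. Write
$$\phi_j^\lambda(Rx;\bar\omega+\eta y)=L^{m-2}\psi(x,y).$$
Then $\partial^2_{yx}\psi(x,y)=(\partial^2_{\omega x}\phi_j)(Rx/\lambda;\bar\omega+\eta y)$. Since $R/\lambda\le\eta$ and $C\eta\le1/L$, condition (3.1) holds with $M=\mathbf B_j$. By (a), this matrix has the required form with $l=n'=n-1$.

Let $X$ have law $R^{-(n-1)}W$ and let $Y$ be uniform on $[0,1)^{n-1}$. Proposition 3.5 gives
$$R^{-(n-1)}\sum_xW(x)|S_jf(x)|^2\lesssim C_1^{2m}R^{-(n-1)}\|f\|_2^2,$$
and $C_1^{2m}\le R^\varepsilon$. ∎

The indicator of a hyperplane $\{x_1=t\}$ is a $\{1\}^c$-weight. Summing in $t$ shows that every dyadic cube $Q$ of side $r\ge1$ satisfies
$$\|\mathbf 1_QS_1\|^2\lesssim R^\varepsilon r.\tag{5.1}$$

### 5.2. The gain from curvature

**Proposition 5.2.** *If $W$ is a strong $I$-weight, then $\|W^{\kappa/2}S_1\|^2\lesssim R^{2\varepsilon}$.*

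Two cubes are said to *touch* if their closures meet. The proposition rests on the following dispersive bound, which is proved in §5.3.

**Lemma 5.3.** *Let $W$ be a strong $I$-weight. Let $Q,Q'\subset[0,R)^n$ be dyadic cubes of side $D\ge1$ which do not touch, but whose parents do. Then*
$$\|W^{1/2}\mathbf 1_QS_1S_1^*\mathbf 1_{Q'}W^{1/2}\|\lesssim R^\varepsilon D^{-(n-k)/2}.$$

*Proof (of Proposition 5.2).* For dyadic $1\le r\le R$ let $E_r:=\{W^\kappa\ge1/r\}$. Since $W\le1$,
$$W^\kappa\le R^{-1}+2\sum_rr^{-1}\mathbf 1_{E_r}.$$
The term $R^{-1}$ is handled by (5.1). It therefore suffices to show that
$$\|\mathbf 1_{E_r}S_1S_1^*\mathbf 1_{E_r}\|\lesssim rR^\varepsilon\log R.\tag{5.2}$$

Partition $[0,R)^n\times[0,R)^n$ into products $Q\times Q'$ of two kinds: touching dyadic cubes of side $r$, and pairs as in Lemma 5.3 with $D\ge r$. By (5.1), a block of the first kind has norm $\lesssim R^\varepsilon r$. Since $\mathbf 1_{E_r}\le r^{1+(n-k)/2}W$, a block of the second kind has norm
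$$\lesssim R^\varepsilon r^{1+(n-k)/2}D^{-(n-k)/2}\le R^\varepsilon r.$$
Each cube occurs in $O(1)$ pairs, so the sum of all blocks of one side length obeys the same bound. There are $O(\log R)$ side lengths, and (5.2) follows. ∎

### 5.3. The proof of the dispersive bound

*Proof (of Lemma 5.3).* The subscript $1$ is dropped from $\phi$, $\chi$ and $\mathbf B$. Since $W\le1$, one may assume $D\ge L^{10}$. Put $r:=\eta D$ and let $r'$ be the power of $L$ in $(r/L,r]$. Then
$$rr'/D=\eta r'=L^{m'}$$
for an integer $m'\ge0$ with $L^{m'}\le r'\le r$. By subdividing into $\lesssim1$ pieces, one may replace $Q$ and $Q'$ with dyadic subcubes $P$ and $P'$ of sides $r$ and $r'$, both of positive weight. Let $x_P,x_{P'}$ be their lower corners and put $v:=(x_P-x_{P'})/D$, so that $1\le|v|\le C$.

*The kernel.* For $x\in P$ and $y\in P'$, the kernel of $S_1S_1^*$ is $\mathcal K(x,y)=\int e(D\Phi)\chi^2\,d\omega$, where
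$$\Phi:=\frac{\phi^\lambda(x;\omega)-\phi^\lambda(y;\omega)}D=\int_0^1\Big\langle\partial_x\phi\Big(\frac{y+t(x-y)}\lambda;\omega\Big),\frac{x-y}D\Big\rangle\,dt .$$
The derivatives of $\Phi$ in $(x/D,y/D,\omega)$ are $O(1)$, and $\partial_\omega\Phi=\mathbf Bv+O(\eta)$ on $3\tau_1$. If $|\mathbf Bv|\ge C\eta$ for a large $C$, then (A) gives $|\mathcal K|\lesssim D^{-2n}$. The block then has norm $\lesssim D^{-n}$, which suffices.

Otherwise, (a) shows that $v=v_1e_1+O(\eta)$, so $1/2\le|v_1|\le C$. By (b),
$$\partial^2_{\omega\omega}\Phi=v_1H+O(\eta+|\omega-\omega_1|).$$
Thus one of $\pm\Phi$ is uniformly convex on a ball of radius $1/C$ about $\omega_1$, and its gradient at $\omega_1$ is $O(\eta)$. It therefore has a unique critical point there, $\omega_*=\omega_1+O(\eta)$. By (A),
$$\mathcal K(x,y)=D^{-(n-1)/2}e(\Psi(x,y))\,b(x/D,y/D),\qquad\Psi:=\phi^\lambda(x;\omega_*)-\phi^\lambda(y;\omega_*),$$
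where $b$ has derivatives $\lesssim1$. Lemma 3.1 allows $b$ to be discarded.

*The mixed Hessian.* Since $\omega_*$ is critical, $\partial_y\Psi=-(\partial_x\phi)(y/\lambda;\omega_*)$. Differentiating this identity and the equation $\partial_\omega\Phi=0$ with respect to $x$ gives
$$D\,\partial^2_{yx}\Psi=\big(\partial^2_{\omega x}\phi(y/\lambda;\omega_*)\big)^\top\big(\partial^2_{\omega\omega}\Phi\big)^{-1}\partial^2_{\omega x}\phi(x/\lambda;\omega_*)=v_1^{-1}M_0+O(\eta).$$
By the implicit function theorem, the middle expression has $O(1)$ derivatives in $x/D$. Define $\psi$ on the product of unit cubes by
$$\Psi(x_P+r\tilde x,\,x_{P'}+r'\tilde y)=L^{m'}\psi(\tilde x,\tilde y).$$
Its mixed Hessian equals $D\,\partial^2_{yx}\Psi$, and each further $\tilde x$-derivative gains a factor $r/D=\eta$. Hence (3.1) holds with $M=v_1^{-1}M_0$. By (c), this matrix has the required form with $l=k-1$.

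*Conclusion.* By Lemma 3.4, $X_P$ is $I$-flat and $X_{P'}$ is strongly $I$-flat, both to depth $m'$. The norm to be estimated equals $(W(P)W(P'))^{1/2}\|\mathcal K\|_{X_P,X_{P'}}$, with $\mathcal K$ written in the rescaled variables. Lemma 3.4 and Proposition 3.5 show that it is
$$\lesssim(rr')^{(k-1)/2}\cdot D^{-(n-1)/2}\cdot R^\varepsilon(rr'/D)^{-(k-1)/2}=R^\varepsilon D^{-(n-k)/2}.\qquad∎$$

## 6. Proof of the $k$-linear estimate

*Proof (of Proposition 4.1).* It remains to verify (4.2). Let $F:=\prod_ju_j^{\beta_j}$, which may be assumed non-zero, and put $\mu:=F^p/\|F\|_{\ell^p}^p$. Apply Lemma 3.3 with $J_1:=I^c$ and $J_j:=\{j\}$ for $2\le j\le k$.

Since $p(1-\beta)=2$ and $\beta=\kappa\beta_1$,
$$\|F\|_{\ell^p}^2=\sum_x\mu^\beta F^2=\sum_x\big(W_1^\kappa u_1^2\big)^{\beta_1}\prod_{j=2}^k\big(W_ju_j^2\big)^{\beta_j}.$$
By Hölder's inequality, this is at most
$$\Big(\sum_xW_1^\kappa u_1^2\Big)^{\beta_1}\prod_{j=2}^k\Big(\sum_xW_ju_j^2\Big)^{\beta_j}.$$
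Each sum is $\lesssim R^{2\varepsilon}$, by (4.3), Proposition 5.2 and Lemma 5.1. ∎

## 7. Going from $k$-linear to linear estimates

### 7.1. The iteration

The remaining step is the broad–narrow argument of Bourgain–Guth [BG], with decoupling for the narrow part as in [G2, GHI]. Each cap will be rescaled directly from the original operator, so no induction over a class of phases is required.

Fix
$$k:=\lfloor n/2\rfloor+1,\qquad p:=\bar p(k,n),\qquad\gamma:=(n-1)p-2n.$$
Then $p$ is the endpoint exponent in Theorem 1.1, for either parity. Since $n-k\ge k-2$,
$$\gamma=\frac{2(n-k)}{n+k-2}\ge(k-2)\Big(\frac p2-1\Big).\tag{7.1}$$

By a partition of unity and a rotation, one may assume that $a$ is supported in a small neighbourhood of a point at which $G=e_n$. From now on, $C$ and $O(\cdot)$ depend only on $\phi$ and $a$, and further dependence is shown by subscripts. Write $f_\tau:=f\mathbf 1_\tau$.

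**Proposition 7.1.** *Given $0<\varepsilon<1/4$, there are an integer $K\ge2$ and $s_0>0$ with the following property. For large $\lambda$ and every cube $\tau$ of side $s\in[\lambda^{-1/2+\varepsilon},s_0]$,*
$$\|T^\lambda f_\tau\|_p^p\le K^{\gamma+\varepsilon}\sum_{\tau'}\|T^\lambda f_{\tau'}\|_p^p+C_\varepsilon\lambda^\varepsilon s^\gamma\|f_\tau\|_p^p,$$
*where the $\tau'$ partition $\tau$ into cubes of side $s/K$.*

*Proof (of Theorem 1.1).* Bounded values of $\lambda$ are trivial. For $s$ a negative power of $K$, let $\Sigma(s):=s^{-\gamma}\sum_\tau\|T^\lambda f_\tau\|_p^p$, summed over the grid of side $s$. In the range of Proposition 7.1,
$$\Sigma(s)\le K^\varepsilon\,\Sigma(s/K)+C_\varepsilon\lambda^\varepsilon\|f\|_p^p.\tag{7.2}$$
On the other hand, (B) and Hölder's inequality give
$$\|T^\lambda f_\tau\|_p^p\le C\lambda\|f_\tau\|_2^2\|f_\tau\|_1^{p-2}\le C\lambda s^{(n-1)(p-2)}\|f_\tau\|_p^p=C\lambda s^{2+\gamma}\|f_\tau\|_p^p.$$
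Thus $\Sigma(s)\le C\lambda^{2\varepsilon}\|f\|_p^p$ once $s<\lambda^{-1/2+\varepsilon}$.

Start from a fixed scale $s_1\le s_0$ and iterate (7.2) until this happens. At most $1+\frac12\log_K\lambda$ steps are needed, so
$$\|T^\lambda f\|_p^p\le C_\varepsilon\Sigma(s_1)\le C_\varepsilon\lambda^{3\varepsilon}\|f\|_p^p.$$
This is the endpoint estimate. Interpolation with the trivial $L^\infty$ bound gives all larger exponents. ∎

The rest of the section proves Proposition 7.1. The number $s_0$ is taken small, and $\lambda$ large, in terms of $K$ and $\varepsilon$.

### 7.2. Parabolic rescaling

Let $\tau=\bar\omega+s[0,1)^{n-1}$ meet the $\omega$-support of $a$. Near the $x$-support, the map $x\mapsto(\partial_\omega\phi(x;\bar\omega),x_n)$ has a smooth inverse $\Gamma(z,t)$, with bounds uniform in $\bar\omega$. Define
$$\tilde\phi(y,t;\xi):=s^{-2}\big[\phi(\Gamma(sy,t);\bar\omega+s\xi)-\phi(\Gamma(sy,t);\bar\omega)\big]$$
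and $\tilde a(y,t;\xi):=a(\Gamma(sy,t);\bar\omega+s\xi)$. Taylor's formula gives
$$\tilde\phi=\langle y,\xi\rangle+\int_0^1(1-r)\big\langle\partial^2_{\omega\omega}\phi(\Gamma(sy,t);\bar\omega+rs\xi)\,\xi,\xi\big\rangle\,dr .$$
Consequently, for bounded $\xi$,
$$\partial_\xi\tilde\phi=y+O(1),\qquad\partial_{(y,t)}\tilde\phi=\big(\xi,\tfrac12\langle\mathcal H\xi,\xi\rangle\big)+O(s),\tag{7.3}$$
where $\mathcal H(y,t):=\partial_t\big[\partial^2_{\omega\omega}\phi(\Gamma(sy,t);\bar\omega)\big]$. The derivatives of the error terms obey the same bounds. The vector $\partial_t\Gamma$ lies in the kernel of $\partial^2_{\omega x}\phi$ and has last co-ordinate $1$, so it is a positive multiple of $G$. Hence $\mathcal H$ is uniformly positive-definite, by H2⁺).

Put $\Lambda:=\lambda s^2\ge\lambda^{2\varepsilon}$ and $g(\xi):=f_\tau(\bar\omega+s\xi)$. Partition $[0,1)^{n-1}$ into cubes $\theta$ of side $1/K$ and set
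$$F_\theta(w):=\int e(\tilde\phi^\Lambda(w;\xi))\,\tilde a^\Lambda(w;\xi)\,g_\theta(\xi)\,d\xi,\qquad F:=\sum_\theta F_\theta .$$
Under the substitution $x=\lambda\Gamma(sy,t)$, $w=\Lambda(y,t)$, one has $|T^\lambda f_\tau(x)|=s^{n-1}|F(w)|$, and similarly for each $\tau'$ and the corresponding $\theta$. The Jacobian $dx/dw$ is comparable to $s^{-(n+1)}$, and $\|g\|_2^p\le s^{-(n-1)}\|f_\tau\|_p^p$. It therefore suffices to prove
$$\|F\|_p^p\le C_\varepsilon K^{\gamma+\varepsilon/2}\sum_\theta\|F_\theta\|_p^p+C_{K,\varepsilon}\lambda^\varepsilon\|g\|_2^p,\tag{7.4}$$
and then to fix $K$ so large that $K^{\varepsilon/2}$ absorbs the constant in the first term.

An error is called *negligible* if it is $O_{K,\varepsilon,N}(\lambda^{-N}\|g\|_2)$ for every $N$. The $F_\theta$ are supported in a common ball of radius $O(\lambda)$, so only $\lambda^{O(1)}$ such errors will arise. The last term in (7.4) absorbs them.

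### 7.3. The dichotomy

Call $(\theta_1,\dots,\theta_k)$ *transverse* if no affine $(k-2)$-plane meets all the closed cubes $2\theta_j$.

**Lemma 7.2.** *A family of cubes $\theta$ either contains a transverse tuple or lies within $O(1/K)$ of an affine $(k-2)$-plane.*

*Proof.* Choose $k-1$ centres spanning a simplex of maximal $(k-2)$-volume. If no simplex has positive volume, all the centres lie in a $(k-2)$-plane. Otherwise, let $\Pi$ be the affine span of the chosen centres.

Suppose that another centre has distance $\delta>k\sqrt n/K$ from $\Pi$. Adjoining it gives a $(k-1)$-simplex, none of whose $k$ faces is larger than the base. Its inradius is therefore at least $\delta/k>\sqrt n/K$, so it does not lie in the $\sqrt n/K$-neighbourhood of any $(k-2)$-plane. Such neighbourhoods are convex, and so the $k$ cubes are transverse. ∎

Tile $\mathbb R^n$ by cubes $Q$ of side $K^2$, keeping those on which some $F_\theta$ is non-zero. For a given $Q$ put $m_\theta:=\sup_Q|F_\theta|$ and $m_*:=\max_\theta m_\theta$. Call $\theta$ *significant* if $m_\theta\ge K^{-3n}m_*$. The cube $Q$ is *broad* if its significant cubes include a transverse tuple, and *narrow* otherwise.

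### 7.4. The broad case

Take $\rho=K^2$ in the definition of $F^\sharp$. On a broad cube, $|F|\le C_K\prod_j(F_{\theta_j}^\sharp)^{1/k}$ for some transverse tuple. There are $O_K(1)$ tuples, so it suffices to show for each of them that
$$\int\prod_{j=1}^k(F_{\theta_j}^\sharp)^{p/k}\le C_{K,\varepsilon}\lambda^\varepsilon\|g\|_2^p.\tag{7.5}$$

For $\nu\in\mathbb Z^{n-1}$, consider the region where $y\in\nu+[0,1)^{n-1}$. Multiply $\tilde a$ by a bump function in $y$ equal to $1$ on $\nu+[-1,2]^{n-1}$, and by a bump function in $\xi$ equal to $1$ on $\theta_j$ and supported in $2\theta_j$. This does not change $F_{\theta_j}^\sharp$ on the region.

The resulting $k$ operators are admissible, with parameters depending only on $K$, $\phi$ and $a$. Conditions 1 and 2 follow from (7.3), which also shows that $G$ is parallel to $(-\mathcal H\xi,1)+O(s)$. By transversality and compactness, $|\bigwedge_j(\xi_j,1)|\ge c_K>0$ for $\xi_j\in2\theta_j$. Since $\mathcal H$ is uniformly positive-definite and Lipschitz, condition 3 holds once $c$ and $s_0$ are small in terms of $K$.

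Let $g_{j,\nu}$ be obtained by restricting the Fourier transform of $g_{\theta_j}$ to $\{\zeta:|\zeta+\Lambda\nu|\le C\Lambda\}$. Outside this ball, the first part of (7.3) shows that the $\xi$-gradient of $\Lambda\tilde\phi+\langle\zeta,\xi\rangle$ is comparable to $|\zeta+\Lambda\nu|$, whilst its higher derivatives are $O(\Lambda)$. By integration by parts, replacing $g_{\theta_j}$ with $g_{j,\nu}$ causes a negligible error.

Up to this error, Proposition 4.1 bounds the integral over the region by $C_{K,\varepsilon}\lambda^\varepsilon\sum_j\|g_{j,\nu}\|_2^p$. The frequency balls have bounded overlap and $p\ge2$, so summing in $\nu$ gives (7.5).

### 7.5. The narrow case

Fix a Schwartz function $\varphi$ with $|\varphi|\ge1$ on $[-1,1]^n$ and Fourier support in $B^n$. For a narrow cube $Q$ with centre $w_Q$, put $\varphi_Q(w):=\varphi((w-w_Q)/K^2)$. Let $\mathcal P_\theta$ be the part over $\theta$ of the paraboloid
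$$\xi\mapsto\big(\xi,\tfrac12\langle\mathcal H(w_Q/\Lambda)\xi,\xi\rangle\big).$$

*Fourier support.* Up to an error negligible in $L^p$ and $L^\infty$, the function $\varphi_QF_\theta$ has Fourier support within $2K^{-2}$ of $\mathcal P_\theta$.

To see this, multiply $F_\theta$ by a bump function at scale $\Lambda^{1/2}$ which equals $1$ on $B(w_Q,\Lambda^{1/2})$. This changes $\varphi_QF_\theta$ negligibly. On the support of the bump, (7.3) places the $w$-gradient of the phase within $O(s+\Lambda^{-1/2})\le K^{-2}/2$ of $\mathcal P_\theta$. By integration by parts, the Fourier transform of the product is negligible in $L^1$ outside the $K^{-2}$-neighbourhood of $\mathcal P_\theta$. Discard that portion and multiply by $\varphi_Q$.

Negligible errors are suppressed from here on.

*Insignificant cubes.* These contribute at most $K^{n-1}K^{-3n}|Q|^{1/p}m_*\le m_*$ to $\|F\|_{L^p(Q)}$. By Bernstein's inequality, $m_*\le C\max_\theta\|\varphi_QF_\theta\|_p$.

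*Significant cubes.* By Lemma 7.2, these lie within $O(1/K)$ of a $(k-2)$-plane $\Pi$, and there are $O(K^{k-2})$ of them. It is claimed that
$$\Big\|\sum_{\theta\text{ significant}}\varphi_QF_\theta\Big\|_p^p\le C_\varepsilon K^{(k-2)(p/2-1)+\varepsilon/2}\sum_\theta\|\varphi_QF_\theta\|_p^p.\tag{7.6}$$
For $k=2$ this is the triangle inequality.

For $k\ge3$, make an affine change of the frequency variables, of distortion $O(1)$, which turns the paraboloid into $\xi_n=|\xi'|^2+|\xi''|^2$ and $\Pi$ into $\{\xi''=0\}$, where $\xi'\in\mathbb R^{k-2}$. On the relevant Fourier supports $|\xi''|=O(1/K)$, and hence
$$\xi_n=|\xi'|^2+O(K^{-2}).$$
Their projections to $\xi'$ lie in boundedly overlapping balls of radius $O(1/K)$. Freeze the spatial variables dual to $\xi''$ and apply (C) with $l=k-2$; this is permitted because $p=2+\frac4{n+k-2}\le2+\frac2{k-2}$. Hölder's inequality in $\theta$, followed by integration in the frozen variables, gives (7.6).

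Finally, $\sum_Q|\varphi_Q|^p\le C$. In view of (7.1), the narrow cubes together contribute at most the first term of (7.4), and by (7.5) the broad cubes contribute at most the second. This proves Proposition 7.1 and completes the proof of Theorem 1.1. ∎

## References

[ACP] G. Alberti, M. Csörnyei and D. Preiss, *Structure of null sets in the plane and applications*, European Congress of Mathematics, EMS, 2005.

[BHR] F. Ballesta-Yagüe, J. Hickman and H. Roy, *Oscillatory integral operators of arbitrary signature: beyond the universal estimates*, arXiv:2611.26265.

[Be1] I. Bejenaru, *The multilinear restriction estimate: a short proof and a refinement*, arXiv:1601.03336.

[Be2] I. Bejenaru, *The almost optimal multilinear restriction estimate for hypersurfaces with curvature: the case of $n-1$ hypersurfaces in $\mathbb R^n$*, Int. Math. Res. Not. (2022).

[BCT] J. Bennett, A. Carbery and T. Tao, *On the multilinear restriction and Kakeya conjectures*, Acta Math. 196 (2006).

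[Bo] J. Bourgain, *Moment inequalities for trigonometric polynomials with spectrum in curved hypersurfaces*, Israel J. Math. 193 (2013).

[BD] J. Bourgain and C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BG] J. Bourgain and L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[CHV] A. Carbery, T. S. Hänninen and S. I. Valdimarsson, *Disentanglement, multilinear duality and factorisation for non-positive operators*, arXiv:2003.03326.

[DJ1] S. Dyatlov and L. Jin, *Resonances for open quantum maps and a fractal uncertainty principle*, arXiv:1608.02238.

[DJ2] S. Dyatlov and L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, arXiv:1702.03619.

[GWX] C. Gao, S. Wu and Y. Xi, *Sharp microlocal Kakeya–Nikodym estimates for eigenfunctions with applications*, arXiv:2509.01116.

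[G1] L. Guth, *A short proof of the multilinear Kakeya inequality*, Math. Proc. Cambridge Philos. Soc. 158 (2015).

[G2] L. Guth, *Restriction estimates using polynomial partitioning II*, Acta Math. 221 (2018).

[GHI] L. Guth, J. Hickman and M. Iliopoulou, *Sharp estimates for oscillatory integral operators via polynomial partitioning*, Acta Math. 223 (2019); arXiv:1710.10349.

[H] L. Hörmander, *Oscillatory integrals and multipliers on $FL^p$*, Ark. Mat. 11 (1973).

[K] H. Knothe, *Contributions to the theory of convex bodies*, Michigan Math. J. 4 (1957).

[L] S. Lee, *Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces*, J. Funct. Anal. 241 (2006).

[So] C. D. Sogge, *Fourier Integrals in Classical Analysis*, 2nd ed., Cambridge University Press, 2017.

[St] E. M. Stein, *Oscillatory integrals in Fourier analysis*, Beijing Lectures in Harmonic Analysis, Princeton University Press, 1986.

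[Ta] T. Tao, *A sharp bilinear restriction estimate for paraboloids*, Geom. Funct. Anal. 13 (2003).

[Te] F. Temur, *The $(n-2)$-linear restriction estimate in $\mathbb R^n$*, arXiv:2610.25907.

[To] P. A. Tomas, *A restriction theorem for the Fourier transform*, Bull. Amer. Math. Soc. 81 (1975).

[WW] H. Wang and S. Wu, *Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities*, arXiv:2411.08871.

[X] *The endpoint $k$-linear restriction estimate for curved surfaces in $\mathbb R^n$*, preprint, arXiv:2612.45401.
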